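\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\title[Inversion of adjunction along exceptional divisors]
{Inversion of adjunction along exceptional divisors in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
We show, in every characteristic, that the log canonicity of a pair is
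detected on any single divisor of discrepancy $-1$ over it, exceptional or not.
\end{abstract}

\maketitle

The ground field $k$ is algebraically closed and of arbitrary characteristic.
A \textit{sub-pair} $(Y,\Delta)$ consists of a normal variety and an
$\bR$-divisor, possibly with negative coefficients, such that $K_Y+\Delta$ is
$\bR$-Cartier. A \textit{divisorial valuation} on $Y$ is a valuation
$v=c\ord_E$, where $c\ge0$ is rational and $E$ is a prime divisor on a normal
variety mapping birationally to $Y$. The trivial valuation is included.
For a non-zero rational form $\omega$ of top degree we put
\[
\ell_v(\omega):=c(1+\ord_E\omega),\qquad
A_\Delta(v):=\ell_v(\omega)-v(\dv\omega+\Delta).
\]
The second number is independent of $\omega$ and is the
\textit{log discrepancy} of $v$. Given a proper morphism $Y\to Z$ and a closed
point $z\in Z$, we call $(Y,\Delta)$ \textit{log canonical over} $z$ if
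$A_\Delta(v)\ge0$ whenever the centre of $v$, regarded as a closed subvariety,
meets the fibre over $z$. If a log resolution exists, as it does in
characteristic zero, this is log canonicity on a neighbourhood of the fibre.

Suppose that $\Delta=S+B$ with $S$ a prime divisor not occurring in $B$, and
let $S^\nu$ be the normalisation of $S$. If $\omega$ has a simple pole along
$S$, then $S$ does not occur in $\dv\omega+\Delta$. The \textit{different}
$B^\nu$ is the $\bR$-divisor determined by
\[
\dv(\operatorname{Res}_S\omega)+B^\nu=(\dv\omega+\Delta)|_{S^\nu};
\]
see \cite[Section 4.1]{K13}. It makes $(S^\nu,B^\nu)$ a sub-pair, and its
formation is compatible with crepant pull-back. Our result is the following.

\begin{theorem}
Let $f\colon Y\to X$ be a proper birational morphism of normal varieties of
dimension at least two, and let $X\to Z$ be a projective morphism whose fibre
over a closed point $z$ is connected. Let $(Y,S+B)$ be a sub-pair as above
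such that $f_*B$ is effective, $-(K_Y+S+B)$ is nef over $Z$, and $S$ meets the
fibre over $z$. Then $(Y,S+B)$ is log canonical over $z$ if and only if
$(S^\nu,B^\nu)$ is log canonical over $z$.
\end{theorem}

The main point is that $S$ may be $f$-exceptional. The basic case is $X=Z$.

\begin{corollary}
Let $(X,\Gamma)$ be a sub-pair with $\Gamma$ effective. Let $S$ be any prime
divisor of log discrepancy zero on a normal proper birational model
$f\colon Y\to X$, and write $K_Y+S+B=f^*(K_X+\Gamma)$. Then $(X,\Gamma)$ is log
canonical at a closed point $x\in f(S)$ if and only if $(S^\nu,B^\nu)$ is log
canonical over $x$.
\end{corollary}

For $Y=X$ in characteristic zero, the corollary is the theorem of Kawakita
\cite{K07}, which settled a conjecture of Shokurov \cite{S92}. Hacon \cite{H14}
and Fujino and Hashizume \cite{FH23} extended it to log canonical centres of any
codimension by the minimal model program. Their theorems concern characteristic
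zero, and they assume that $(X,\Gamma)$ is log canonical at the generic point of
$f(S)$; when $f(S)$ is a point, this assumption is the whole conclusion. Hacon's
condition on the centre is defined by thresholds of $(S^\nu,B^\nu)$ and amounts
to the log canonicity of this sub-pair. The corollary therefore removes from his
criterion both the generic log canonicity and the restriction on the
characteristic. The theorem also applies to generalised pairs, for which see
\cite{F20} and \cite{HP24} in characteristic zero, and it imposes no
$\bR$-Cartier condition on $X$.

For earlier cases in positive characteristic we refer to \cite{BP26}, and to
\cite{IR17} for the Mather--Jacobian version. The analogous equality of minimal
log discrepancies is false in general \cite{NS26}; see \cite{GNS26} for
divisorially log terminal pairs. We do not treat mixed characteristic, and we do
not prove that log canonicity is an open condition in positive characteristic.

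The proof has two halves. The hypothesis on $S$ bounds the log discrepancy from
below on valuations close to $\ord_S$ (Lemma \ref{lem:near}). On the other hand,
a divisor of negative log discrepancy allows one to lower the log discrepancy of
a valuation while moving it only slightly (Lemma \ref{lem:convex}). The latter is
a convexity property, akin to that found by Xu and Zhuang \cite{XZ21} for
Kawamata log terminal singularities in characteristic zero. We obtain it by
deforming germs of curves. The argument borrows the counting of dimensions of
arcs from \cite{EMY03}, finite-dimensional deformation spaces of arcs from
\cite{GK00} and \cite{D02}, and the use of Frobenius to suppress the genus from
Mori \cite{M79}. In positive characteristic, resolution of singularities and
vanishing theorems are needed only for surfaces.

We start with two lemmas on valuations. By Zariski's criterion
\cite[Lemma 2.45]{KM98}, a non-trivial discrete valuation of a function field of
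dimension $n$ is divisorial exactly when its residue field has transcendence
degree $n-1$. Hence being divisorial passes to subfields and to finite
extensions.

\begin{lemma}\label{lem:form}
Let $v$ be a divisorial valuation of a function field $L$ of dimension $n$. Let
$L'$ be a function field of dimension $n-1$, embedded over $k$ in the completion
of $L$, with a separating transcendence basis $\xi_1,\dots,\xi_{n-1}$ lying in
$L$. Then $v':=v|_{L'}$ is divisorial, and for $\xi_n\in L^\times$,
\[
\ell_v(d\xi_1\wedge\dots\wedge d\xi_{n-1}\wedge d\xi_n/\xi_n)\ge
\ell_{v'}(d\xi_1\wedge\dots\wedge d\xi_{n-1}).
\]
\end{lemma}

\begin{proof}
The first assertion follows by passing through $k(\xi_1,\dots,\xi_{n-1})$. Let
$\theta_1,\dots,\theta_n$ be a basis of the logarithmic vector fields at the
generic point of the divisor defining $v$. They extend to the completion and
satisfy $v(\theta_i\phi)\ge v(\phi)$, and
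$\ell_v(\omega)=v(\omega(\theta_1,\dots,\theta_n))$. Choose $\eta_i\in L'$ such
that $\omega':=\bigwedge_{i<n}d\eta_i/\eta_i$ has $\ell_{v'}(\omega')=0$, and
write $d\xi_1\wedge\dots\wedge d\xi_{n-1}=\phi\omega'$. The right-hand side is
$v(\phi)$. The left-hand side is $v(\phi)$ plus the value of the determinant with
entries $\theta_j\eta_i/\eta_i$ and $\theta_j\xi_n/\xi_n$, which is non-negative.
\end{proof}

From here on $\Delta:=S+B$, and we write $A$ for $A_\Delta$ and $A(E)$ for
$A(\ord_E)$.

\begin{lemma}\label{lem:lift}
Let $E$ be a prime divisor over $Y$ and $G$ a prime divisor over $E$. There are
prime divisors $E_N$ over $Y$, for $N\ge1$, with the same centre on $Y$ as $G$
and with the following properties.
\begin{enumerate}
\item For each rational function $\phi\ne0$, the number
$\ord_{E_N}\phi-N\ord_E\phi$ is constant for large $N$. The constant is
$\ord_G(\phi|_E)$ if $\ord_E\phi=0$.
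\item The number $A(E_N)-NA(E)$ is constant for large $N$. The constant is
$A_{B^\nu}(G)$ if $E=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an affine normal model of $E$ containing $G$, and adjoin lifts of generators
of its ring to an affine chart of the ambient variety. Then resolve the
two-dimensional local ring at the generic point of $G$ by \cite{L78}. We obtain a
non-singular variety $U$, mapping birationally to $Y$, on which $E=(\eta=0)$ and
$G=(\eta=\eta'=0)$ for two coordinates $\eta,\eta'$. Let $E_N$ be given by the
weights $(N,1)$. A regular function $\phi$ with $\phi|_E\ne0$ has
$\ord_{E_N}\phi=\ord_G(\phi|_E)$ for large $N$, which gives (1). If $\Delta_U$ is
the crepant pull-back of $\Delta$, then $A(E_N)=N+1-\ord_{E_N}\Delta_U$, so (2)
follows from (1).
\end{proof}

Lemma \ref{lem:lift} with $E=S$ proves the only-if part of the theorem.

For the converse we first reduce to the case $X=Z$. By Chow's lemma and Stein
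factorisation we may suppose that $f$ is projective and that
$Z=\Spec H^0(X,\cO_X)$. For a very ample $\cL$ on $X$, set
\[
X':=\Spec\bigoplus_{m\ge0}H^0(X,\cL^m),\qquad
Y':=\Spec_Y\bigoplus_{m\ge0}f^*\cL^m.
\]
Then $X'$ is normal and $Y'\to X'$ is projective and birational. Let $\Delta'$ be
the pull-back of $\Delta$ plus the zero section. Its push-forward to $X'$ is
effective, and $K_{Y'}+\Delta'$ is the pull-back of $K_Y+\Delta$. The fibre of
$Y'$ over the vertex $x$ lying above $z$ is the fibre of $Y$ over $z$, placed in
the zero section. Locally on $Y$, passing to $Y'$ means taking the product with
$(\bA^1,0)$, and the same is true of the different. This operation preserves log
canonicity by Lemma \ref{lem:form}, applied with $\xi_n$ the coordinate of
$\bA^1$. It also preserves its failure, since $E\times\bA^1$ has the same log
discrepancy as $E$. Thus it suffices to treat $Y'\to X'$ at $x$.

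We therefore assume henceforth that $X=Z$ is affine of dimension $n\ge2$ and that
$f$ is projective. We write $x$ for $z$, $\cO_X$ for the ring of $X$, and $\fm$
for the ideal of $x$. An \textit{arc} on an affine variety $\Spec P$ is a
$k$-homomorphism $\gamma\colon P\to L[[\tau]]$ with $L$ a field. We use Newton's
method in the following form.

\begin{lemma}\label{lem:newton}
Let $\xi=(\xi_1,\dots,\xi_n)\colon\Spec P\to\bA^n$ be a morphism of varieties
which is \'etale at a prime $\fp$. There exists $h_0\in P\setminus\fp$ such that
$\xi$ is \'etale where $h_0\ne0$ and every multiple $h$ of $h_0$ has the following
property. Let $\gamma$ be an arc over $L$ with $e:=\ord_\gamma h$ finite, let
$m>2e$, and let $J$ be an ideal in an $L$-algebra $\Lambda$. If
$y\in\Lambda[[\tau]]^n$ is congruent to $\gamma(\xi)$ modulo $\tau^mJ[[\tau]]$,
then there is a homomorphism $\gamma'\colon P\to\Lambda[[\tau]]$ with
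$\gamma'(\xi)=y$ which is congruent to $\gamma$ modulo $\tau^{m-e}J[[\tau]]$.
\end{lemma}

\begin{proof}
Write $P=k[\xi,u_1,\dots,u_l]/I$. Choose $F_1,\dots,F_l\in I$ and a polynomial
$h_0$, non-zero at $\fp$, which is divisible by $\det(\partial F/\partial u)$ and
satisfies $h_0I\subset(F)$. We solve $F(y,u)=0$ starting from $\gamma(u)$. As long
as $u\equiv\gamma(u)$ modulo $\tau^{m-e}$, the value $h_0(y,u)$ divides $\tau^e$.
Hence an error in $\tau^rJ[[\tau]]$ with $r\ge m$ is reduced to one in
$\tau^{2r-2e}J[[\tau]]$ by a correction in $\tau^{r-e}J[[\tau]]$. The process
converges, and the limit annihilates $I$ because $h_0(y,u)$ is not a zero divisor.
\end{proof}

We can now carry out the first half of the proof.

\begin{lemma}\label{lem:near}
There is a finite set $\Psi$ of non-zero rational functions, each vanishing along
$S$, with the following property. If a divisorial valuation $w$ has centre $x$ and
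is positive on $\Psi$, then there is a divisorial valuation $w'$ on $S^\nu$,
centred in the fibre over $x$, such that $A_{B^\nu}(w')\le A(w)$. If $f(S)\ne x$,
then moreover $w'(\fm)\ge w(\fm)$.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many affine charts on which $K_Y+\Delta$ is $\bR$-linearly
trivial. A chart disjoint from $S$ carries a regular function with a pole along
$S$. We put its inverse into $\Psi$, so that $w$ has no centre on that chart.

Let $\Spec P$ be a chart meeting $S$, and $I_S\subset P$ the ideal of $S$. Take
$\xi_1,\dots,\xi_n\in P$ which are \'etale coordinates at the generic point of
$S$, with $\xi_n\in I_S$. On this chart we can write
\[
\dv(d\xi_1\wedge\dots\wedge d\xi_{n-1}\wedge d\xi_n/\xi_n)+\Delta
=\sum_ir_i\dv\phi_i,\qquad r_i\in\bR,\quad \phi_i\in P\setminus I_S.
\]
Choose $h\in P\setminus I_S$ as in Lemma \ref{lem:newton}, divisible by all
$\phi_i$ and such that $hI_S\subset(\xi_n)$. If $f(S)\ne x$ we also arrange that
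$h\in\fm P$. We put $\xi_n/h^2$ into $\Psi$.

Suppose that $w$ has a centre on this chart. After rescaling $w$, completion gives
an arc $\gamma\colon P\to L[[\tau]]$ with $\ord_\gamma=w$. As $w(\xi_n)>2w(h)$,
Lemma \ref{lem:newton} yields an arc $\gamma'$, congruent to $\gamma$ modulo
$\tau^{w(h)+1}$, with $\gamma'(\xi_n)=0$ and $\gamma'(\xi_i)=\gamma(\xi_i)$ for
$i<n$. It annihilates $I_S$. It is injective on $P/I_S$, since the images of
$\xi_1,\dots,\xi_{n-1}$ are algebraically independent. The valuation
$w':=\ord_{\gamma'}$ of $k(S)$ has the same centre as $w$ and the same values on
the $\phi_i$. Hence Lemma \ref{lem:form} gives $A_{B^\nu}(w')\le A(w)$. If
$f(S)\ne x$, then $w(\fm)\le w(h)$, and the congruence gives $w'(\fm)\ge w(\fm)$.
\end{proof}

We turn to the second half, in which $S$ plays no role. Fix a separating
transcendence basis $\xi_1,\dots,\xi_n\in\cO_X$, and set
\[
\omega:=d\xi_1\wedge\dots\wedge d\xi_n,\qquad D:=\dv_Y\omega+\Delta .
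\]
Fix also an effective Cartier divisor $H$ on $Y$ such that $-H$ is $f$-ample. Let
$\Phi$ be a finite set of non-zero elements of $\cO_X$, with product $h$, and let
$\langle\Phi\rangle$ be the multiplicative group it generates. By enlarging $\Phi$
we always assume the following.
\begin{enumerate}
\item $\Phi$ contains generators of $\fm$, and $h$ is as in Lemma
\ref{lem:newton} for $\xi\colon X\to\bA^n$.
\item On $Y$, the zero locus of $h$ contains the exceptional locus and the
supports of $D$ and $H$.
\item $Y$ is covered by affine charts whose rings are generated over $\cO_X$ by
elements of $\langle\Phi\rangle$, and on which $D$ is an $\bR$-linear combination
of divisors of elements of $\Phi$.
\end{enumerate}
Choose $b>0$ such that both $b\dv h\pm D$ are effective. Then
\begin{equation}\label{eq:trivial}
A(w)=\ell_w(\omega)-w(D)\ge-b\,w(h)
\end{equation}
for every divisorial valuation $w$ on $X$. All arcs on $X$ considered below have
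finite order on $h$, so they lift to $Y$. By the third condition, if such an arc
$\gamma$ and a valuation $w$ on $X$ have the same orders on $\Phi$, then
$\ord_\gamma D=w(D)$.

We say that $\Phi$ is \textit{adapted} to a prime divisor $E$ over $X$ if $E$
appears as $(\eta_n=0)$ on a non-singular affine model $U\to X$ with \'etale
coordinates $\eta_1,\dots,\eta_n$, such that $\langle\Phi\rangle$ contains
$\eta_n$, the Jacobian $\det(\partial\xi/\partial\eta)$, and generators of the ring
of $U$ over $\cO_X$. This too is achieved by enlarging $\Phi$. In that case an arc
$\beta$ is \textit{of type} $v=c\ord_E$ if $\ord_\beta=v$ on $\Phi$. Such an arc
lifts to $U$, with $\ord_\beta\eta_n=c$ and
$\ord_\beta\det(\partial\xi/\partial\eta)=\ell_v(\omega)-c$.

The next lemma converts arcs into valuations. It rests on the fact that, in any
characteristic, the generic point of an irreducible closed cylinder in the arc
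space of a non-singular variety defines a divisorial valuation
\cite[Lemma 3.4]{Z17}.

\begin{lemma}\label{lem:arc}
Let $\gamma$ be an arc on $X$ and let $m>2\ord_\gamma h$. Let $d$ be the
transcendence degree over $k$ of the coefficients of $\gamma(\xi)$ modulo
$\tau^m$. Then there is a divisorial valuation $w$ on $X$ with $w=\ord_\gamma$ on
$\Phi$ and $\ell_w(\omega)\le nm-d$.
\end{lemma}

\begin{proof}
Add independent variables to all the coefficients of $\gamma(\xi)$ in degrees at
least $m$. By Lemma \ref{lem:newton} the result is $\gamma'(\xi)$ for an arc
$\gamma'$ with the same orders on $\Phi$ as $\gamma$. It is the generic point of a
cylinder of codimension $nm-d$ in the arc space of $\bA^n$. Hence
$w:=\ord_{\gamma'}$ is a divisorial valuation $c\ord_E$. We may suppose $c>0$. Lift
$\gamma'$ to a non-singular model $U$ with coordinates $\eta$ on which
$E=(\eta_n=0)$. Let $e$ be the order of $\det(\partial\xi/\partial\eta)$, so that
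$\ell_w(\omega)=c+e$.

For large $M$, the jets modulo $\tau^M$ on $U$ with these two orders $c$ and $e$
form a set of dimension at most $nM-c$. Along such a jet, the kernel of
$\partial\xi/\partial\eta$ has dimension $e$ and consists of vectors divisible by
$\tau^{M-e}$. Adding one of them to $\eta$ changes neither the two orders nor the
image jet on $\bA^n$. The image of the set thus has codimension at least $c+e$,
and it contains the jet of $\gamma'(\xi)$.
\end{proof}

The heart of the argument is that the log discrepancy does not increase when a
germ of a curve degenerates.

\begin{lemma}\label{lem:degenerate}
Let $K\supset k$ be an algebraically closed field. Let $\Sigma$ be a flat affine
family of curves over the local ring of a closed point on a non-singular
$K$-curve, with reduced special fibre and smooth generic fibre. Let $t$ be a
function on $\Sigma$ whose zero scheme is finite and flat over the base, and whose
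zeros on the generic fibre are rational. Let $\Sigma\to X$ be a $k$-morphism which
sends $(t=0)$ to $x$ and its complement into the non-singular locus.

Let $\alpha_j$ and $\beta_i$ be the arcs given by the branches at $t=0$ of the
special and the generic fibre respectively, and assume that they have finite order
on $h$. For each $i$, suppose either that $a_i=(3n+b)\ord_{\beta_i}h$, or that
$\beta_i$ is of type $v_i$ and $a_i=A(v_i)$. Then for every $\epsilon>0$ there are
divisorial valuations $w_j$ on $X$ such that, for all $\phi\in\Phi$,
\[
w_j(\phi)\le\ord_{\alpha_j}\phi,\qquad
\sum_jw_j(\phi)\ge\sum_i\ord_{\beta_i}\phi,\qquad
\sum_jA(w_j)\le\sum_ia_i+\epsilon .
\]
\end{lemma}

\begin{proof}
Let $s$ be a parameter of the base, and $R$ the completion of the ring of $\Sigma$
along $(s,t)$. It is finite and free over $K[[s,t]]$. For a $K[[s]]$-algebra
$\Lambda$ put $R_\Lambda:=R\otimes_{K[[s,t]]}\Lambda[[t]]$. If $s$ is invertible in
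$\Lambda$, then $R_\Lambda=\prod_i\Lambda[[\tau]]$. If $s=0$ in $\Lambda$,
normalisation gives a map $R_\Lambda\to\prod_j\Lambda[[\tau]]$. Let $\delta$ be the
dimension of its cokernel for $\Lambda=K$. In Steps 1 to 4 we prove the lemma with
$n\delta$ in place of $\epsilon$, and in Step 5 we remove this error.

\smallskip
\textit{Step} 1.
A \textit{degeneration} consists of a ring $Q=K'[[\sigma]]$ with $K'\supset K$
algebraically closed, an injective local $K$-homomorphism $K[[s]]\to Q$, and a
$k$-homomorphism $\gamma\colon\cO_X\to R_Q$, subject to three conditions.
\begin{itemize}
\item[(i)] The induced arcs $\gamma_j$ over $K'$ satisfy
$\ord_{\gamma_j}\le\ord_{\alpha_j}$ on $\Phi$.
\item[(ii)] The induced arcs over $\Omega:=K'((\sigma))$ have the same orders on
$\Phi$ as the corresponding $\beta_i$.
\item[(iii)] The locus $\sigma t\ne0$ in $\Spec R_Q$ maps into the non-singular
locus of $X$.
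\end{itemize}
The given morphism is a degeneration. We choose one for which
$\sum_j\ord_{\gamma_j}h$ is least.

By excellence $R_Q[1/\sigma]$ is regular of dimension one, and by (i) the algebra
$R_Q/(h)$ is finite and free over $Q$. After a finite extension of $Q$, all the
zeros $\zeta$ of $h$ on $\Spec R_Q[1/\sigma]$ are rational over $\Omega$, and each
defines an arc over $\Omega$. Among them are the zeros $\zeta_i$ of $t$. The
freeness of $R_Q/(\phi)$ gives
\begin{equation}\label{eq:conserve}
\sum_j\ord_{\gamma_j}\phi=\sum_\zeta\ord_\zeta\phi\qquad(\phi\in\Phi).
\end{equation}
Take a resolution of the surface $\Spec R_Q$ which maps to $Y$, and let $C$ be the
exceptional part of $\dv\sigma$ on it. Computing $D\cdot\dv\sigma$ in two ways
gives $\sum_j\ord_{\gamma_j}D+D\cdot C=\sum_\zeta\ord_\zeta D$. Since $-D$ is
$f$-nef,
\begin{equation}\label{eq:nef}
\sum_j\ord_{\gamma_j}D\ge\sum_\zeta\ord_\zeta D .
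\end{equation}

We attach an integer $c_\zeta$ to each $\zeta$. If $t(\zeta)\ne0$, the arc lies in
the non-singular locus of $X$ and we put $c_\zeta:=\ord_\zeta\dv_X\omega$. Over
that locus $D-f^*\dv_X\omega$ is effective by the negativity lemma
\cite[Lemma 3.39]{KM98}, because its negative is $f$-nef and its push-forward is
$f_*\Delta\ge0$. So $c_\zeta\le\ord_\zeta D$. For $\zeta=\zeta_i$ we put
$c_\zeta:=3n\ord_\zeta h$ or $c_\zeta:=\ell_{v_i}(\omega)$, according to the choice
of $a_i$. With $c:=\sum_\zeta c_\zeta$ we obtain
\begin{equation}\label{eq:cost}
c-\sum_\zeta\ord_\zeta D\le\sum_ia_i .
\end{equation}

\smallskip
\textit{Step} 2.
We construct a space of deformations of $\gamma$. Take
$m>2\max_j\ord_{\alpha_j}h$, and $e_1,\dots,e_N\in R_Q$ forming a $Q$-basis of
$R_Q/(t^m)$. Let $P$ be the power series ring over $Q$ in $nN$ variables
$u_{lr}$, let $\fn$ be the ideal they generate, and put
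\[
y_l:=\gamma(\xi_l)+\sum_ru_{lr}e_r\in R_P\qquad(1\le l\le n).
\]
The image of $h$ in $R_{K'}[1/t]$ is a unit. By \'etaleness, for each Artinian
quotient $\Lambda$ of $P$, the reduction $\cO_X\to R_{K'}$ of $\gamma$ has a unique
lift $\cO_X\to R_\Lambda[1/t]$ sending $\xi$ to $y$. Expand the images of
generators of $\cO_X$ in a basis of $R$ over $K[[s,t]]$. The coefficients of the
negative powers of $t$ are compatible as $\Lambda$ varies. Let $I\subset P$ be the
ideal generated by their limits. For a complete Noetherian local $P$-algebra
$\Lambda$ with residue field $K'$, a lift $\cO_X\to R_\Lambda$ sending $\xi$ to $y$
then exists if and only if $I\Lambda=0$, and it is unique.

Over $(P/I)[1/\sigma]$ we impose the further condition that, for each $i$, the
image of $h$ in the $i$-th power series ring has order at least
$\ord_{\beta_i}h$. Let $I'\subset P$ be the inverse image of the ideal defining
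this condition. Setting $u=0$ recovers $\gamma$, so $I'\subset\fn$.

\smallskip
\textit{Step} 3.
We claim that there is a prime $\fp$ of height at most $c$ with
$I'\subset\fp\subset\fn$. The completion of $P_\fn$ is $\Omega[[u]]$. For each
$\zeta$ we shall find $c_\zeta$ elements of its maximal ideal with the following
property. Over any Artinian quotient $\Lambda$ in which they vanish, the arc at
$\zeta$ lifts to $\cO_X\to\Lambda[[\tau]]$ with $\xi\mapsto y$, and if
$\zeta=\zeta_i$ the image of $h$ has order at least $\ord_{\beta_i}h$.

In the case $c_\zeta=3n\ord_\zeta h$, we take the coefficients of $y-\gamma(\xi)$
in degrees less than $3\ord_\zeta h$ and apply Lemma \ref{lem:newton}. In the other
cases the arc lies on a non-singular variety $U$ with \'etale coordinates $\eta$,
either open in $X$ or provided by the type. Put
$T:=\Omega[[\tau]]^{n-1}\oplus\tau^d\Omega[[\tau]]$, where $d=0$ if $t(\zeta)\ne0$
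and $d=\ord_\zeta\eta_n$ otherwise. The matrix $\partial\xi/\partial\eta$ embeds
$T$ in $\Omega[[\tau]]^n$ with codimension $c_\zeta$. Choose a complementary
subspace $T'$. By induction on the length of an Artinian quotient $\Lambda$ of
$\Omega[[u]]$, the equation
\[
\xi(\eta+\theta)+\theta'=y
\]
has a unique solution $\theta\in T\otimes\fm_\Lambda$,
$\theta'\in T'\otimes\fm_\Lambda$. The limits of the $c_\zeta$ coordinates of
$\theta'$ are the required elements. The condition on $h$ holds because
$\eta_n+\theta_n$ is divisible by $\tau^d$.

Now let $\Lambda$ be an Artinian quotient in which all these $c$ elements vanish.
By \'etaleness $\gamma$ has a unique lift to
$R_Q[1/(\sigma h)]\otimes_\Omega\Lambda$ with $\xi\mapsto y$. It agrees with the
local lifts just constructed, so it takes values in
$R_Q[1/\sigma]\otimes_\Omega\Lambda$. As $\cO_X$ is finitely generated, it even
takes values in $R_Q\otimes_Q\Lambda_0=R_{\Lambda_0}$, where
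$\Lambda_0\subset\Lambda$ is generated over $Q$ by the $u_{lr}$ and finitely many
other nilpotent elements. This ring is finite over $Q$ and local. Step 2 shows
that $I\Lambda=0$, and then $I'\Lambda=0$. Thus $I'\Omega[[u]]$ lies in a proper
ideal generated by $c$ elements. The claim follows from Krull's theorem and the
flatness of $\Omega[[u]]$ over $P$.

\smallskip
\textit{Step} 4.
Put $\bar P:=P/\fp$ and let $\fq$ be a minimal prime over $\sigma\bar P$. Then
$\dim\bar P/\fq\ge nN-c$. By normalising $\bar P_\fq$, completing and extending
the residue field, we obtain a $K'$-embedding of $\bar P$ into a ring
$Q'=K''[[\sigma']]$, with $K''$ algebraically closed, whose maximal ideal lies over
$\fq$. We check that the induced $\gamma'\colon\cO_X\to R_{Q'}$ is a degeneration.

Orders do not increase under generisation. Hence
$\ord_{\gamma'_j}\le\ord_{\gamma_j}$ on $\Phi$, which gives (i). For the same
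reason the orders in (ii) are at most those of $\beta_i$, and they are equal
because $I'\subset\fp$.

For (iii), let $\fj\ni h$ be the ideal of the singular locus of $X$, and $\hat P$
the completion of $\bar P_\fn$. The algebra $R_{\bar P}/(h)$ is finite over
$\bar P$, and its base change to $\hat P$ is a product of local algebras indexed by
the $\zeta$. If $t(\zeta)\ne0$, then $\fj$ generates the unit ideal of that factor.
The factor at $\zeta_i$ is $t$-adically complete, so it is $\hat P[[\tau]]/(h)$.
Here $h$ is a unit times a power of $\tau$, so $t$ is nilpotent in this factor. It
follows that $\fj R_{\bar P}$ contains a power of $t$ multiplied by a non-zero
element of $\bar P$. This gives (iii).

By the minimality of $\gamma$ we conclude that $\ord_{\gamma'_j}=\ord_{\gamma_j}$
on $\Phi$. The images of the $u_{lr}$ in $\bar P/\fq$ have transcendence degree at
least $\dim\bar P/\fq$ over $K'$. Up to constants, they are the coordinates of
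$\gamma'(\xi)$ in $(R_{K''}/(t^m))^n$. The linear map
$R_K/(t^m)\to\prod_jK[[\tau]]/(t^m)$ between spaces of dimension $N$ has rank at
least $N-\delta$. Hence the coefficients of all the $\gamma'_j(\xi)$ modulo $t^m$
have transcendence degree at least $nN-c-n\delta$. Lemma \ref{lem:arc}, applied to
each branch, gives valuations $w_j$ with $w_j=\ord_{\gamma_j}$ on $\Phi$ and
\[
\sum_j\ell_{w_j}(\omega)\le c+n\delta .
\]
The first two assertions follow from (i), (ii) and \eqref{eq:conserve}. Since
$w_j(D)=\ord_{\gamma_j}D$, we get $\sum_jA(w_j)\le\sum_ia_i+n\delta$ from
\eqref{eq:nef} and \eqref{eq:cost}.

\smallskip
\textit{Step} 5.
Suppose that $k$ has characteristic $p>0$, and let $q$ be a power of $p$. Compose
$\Sigma\to X$ with the $q$-th power Frobenius of $\Sigma$, twisting the
$K$-structure of the source so that it remains a $k$-morphism. All the orders and
the $a_i$ are multiplied by $q$, while $\delta$ is unchanged. Dividing the
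resulting valuations by $q$ replaces the error by $n\delta/q$, as required.

Suppose that $k$ has characteristic zero. Replace $\Delta$ by $\Delta+\epsilon'H$
with $\epsilon'>0$ small. This does not increase the $a_i$, and it changes
$A(w_j)$ by at most a fixed multiple of $\epsilon'\ord_{\alpha_j}h$. So we may
assume that $-D$ is $f$-ample. Take a log resolution $\bar Y\to Y$ of $(h=0)$, and
spread out all the data over a finitely generated subring of $K$. The hypotheses
and the orders along the branches persist on a general geometric closed fibre,
where we obtain valuations $w_j$. Replace each by the monomial valuation with the
same values on the components of $(h=0)\subset\bar Y$. This keeps the values on
$\Phi$ and does not increase the log discrepancy. The monomial valuations with the
same weights in characteristic zero have the required properties.
\end{proof}

We shall apply Lemma \ref{lem:degenerate} to a pencil on a surface. For an
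exceptional curve $C$ on a resolution of a normal surface singularity, let
$C^\vee$ be the exceptional $\bQ$-divisor which has degree $-1$ on $C$ and degree
$0$ on the other exceptional curves. All its coefficients are positive. The next
lemma is an inequality of Izumi type, proved along the lines of \cite{R89} and
\cite{HS01}. What matters is that $\mu$ is independent of $E$.

\begin{lemma}\label{lem:surface}
Let $F$ be a prime divisor over $X$ with centre $x$. There is a rational number
$\mu>0$ with the following property. For every prime divisor $E$ over $X$ with
centre $x$ and every $\Phi$, there exist a normal surface germ $o\in V$ over an
algebraically closed field $K\supset k$, a $k$-morphism $V\to X$, and exceptional
curves $C_E,C_F$ on a resolution $\tilde V\to V$, such that
\begin{enumerate}
\item $o$ maps to $x$, and $V\setminus o$ maps into the non-singular locus of $X$,
\item $\ord_{C_E}=\ord_E$ and $\ord_{C_F}=\ord_F$ on $\Phi$,
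\item all the coefficients of $C_E^\vee-\mu\ord_E(\fm)C_F^\vee$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Take functions $\phi_0,\dots,\phi_{n-1}\in\cO_X$ of the same order $d>0$ along
$F$, whose ratios give a transcendence basis of $k(F)$. Then $F$ appears on the
normalised blow-up $W$ of $\fa:=(\phi_0,\dots,\phi_{n-1})+\fm^d$. Write
$\fa\cO_W=\cO_W(-G)$ with $G=\sum_{i=1}^rd_iG_i$ and $G_1=F$. Call $G_i$ and $G_j$
\textit{adjacent} if their intersection has a component of dimension $n-2$. Any
two components are joined by a chain of adjacent ones. Indeed $G$ is connected,
the completed local rings of $W$ are domains, and a hypersurface in a complete
local domain is connected in codimension one \cite[XIII, 2.1]{SGA2}.

A general curve transversal to $E$ gives an integral curve $T\subset W$ having a
branch $\alpha$ with $\ord_\alpha=\ord_E$ on $\Phi$. For large $l$, choose a
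finite-dimensional space $M_1$ of sections generating $\cI_T(-lG)$ and a
finite-dimensional very ample space $M_2$ of sections of $\cO_W(-lG)$. Let $k'$ be
the function field of $(M_1M_2)^{n-2}$, let $K$ be its algebraic closure, and let
$W'\subset W_{k'}$ be the intersection of the $n-2$ generic members of $M_1M_2$.

This system is very ample off $T$. By Bertini's theorems, $W'_K$ is an irreducible
surface containing $T$. It is non-singular in codimension one, including at the
generic point of $T$, and each $G_i$ cuts out on it an irreducible, generically
reduced curve $\Gamma_i$. Away from $G$ it has only finitely many points over the
singular locus of $X$, since that locus has codimension at least two. On the
normalisation $V'$ of $W'_K$ we use Mumford's intersection numbers. We claim that
\begin{equation}\label{eq:numbers}
-G\cdot\Gamma_i\le b_1l^{n-2}\ \text{ for all $i$},\qquad
\Gamma_i\cdot\Gamma_j\ge b_2l^{n-2}\ \text{ for adjacent $G_i,G_j$},
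\end{equation}
with positive constants $b_1,b_2$ depending only on $W$ and $G$.

The first number is $(2l)^{n-2}(-G)^{n-1}\cdot G_i$. The second estimate is
clear for $n=2$. For $n\ge3$, let $\Pi$ be a component of $G_i\cap G_j$ of dimension
$n-2$, and let $\iota>0$ be the Mumford intersection number of $G_i$ and $G_j$ in
the two-dimensional normal local ring $\cO_{W,\Pi}$. The scheme $W'\setminus T$ is
a localisation of a vector bundle over $W\setminus T$. Hence it meets $\Pi$ in one
closed point, and a resolution of $\cO_{W,\Pi}$ pulls back to a resolution at that
point with the same intersection numbers. So the point contributes $\iota$ times
its degree over $k'$, and this contribution is unchanged on extending $k'$ to $K$
and normalising. The degree is at least $l^{n-2}$, because special members of the
form $\rho_1\rho_2$, with $\rho_1\in M_1$ and $\rho_2\in M_2$ general, already cut
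out that many isolated points on $\Pi\setminus T$. This proves \eqref{eq:numbers}.

In particular $\bigcup_i\Gamma_i$ is connected. The Stein factorisation of
$V'\to X_K$ contracts it to a germ $o\in V$ satisfying (1). Resolve $V'$, and blow
up along $\alpha$ until this branch crosses an exceptional curve $C_E$
transversally at a point on no other component of $(h=0)$. Let $C_F$ be the
transform of $\Gamma_1$. Then (2) holds.

The divisor $C_F^\vee$ is the pull-back of a divisor
$\Xi=\sum_i\lambda_id_i\Gamma_i$ on $V'$, with $\lambda_i>0$ and
$\Xi\cdot\Gamma_i\le0$. For $\lambda>0$ put $J:=\{j\mid\lambda_j\le\lambda\}$.
Summing $d_j\Gamma_j\cdot\Xi\le0$ over $j\in J$ gives
\[
\sum_{j\in J,\ i\notin J}(\lambda_i-\lambda_j)d_id_j\,\Gamma_i\cdot\Gamma_j
\le\sum_{j\in J}\lambda_jd_j(-G\cdot\Gamma_j).
\]
If $J$ and its complement are non-empty, then \eqref{eq:numbers} shows that some
$i\notin J$ has $\lambda_i\le b_3\lambda$, where $b_3:=1+b_1b_2^{-1}\sum_jd_j$.
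Hence $\min_i\lambda_i\ge b_3^{-r}\lambda_1$. Choose a positive rational
$\mu$ with $2\mu d_1\le b_3^{-r}$. Since $\Xi\ge(\min_i\lambda_i)G$ and
$\ord_{C_E}G\ge\ord_E\fm$, the symmetry of the intersection form gives
\[
\ord_{C_F}C_E^\vee=\ord_{C_E}C_F^\vee\ge2\mu\ord_E(\fm)\ord_{C_F}C_F^\vee .
\]
Thus $C_E^\vee-2\mu\ord_E(\fm)C_F^\vee$ has non-negative coefficient along $C_F$
and non-positive degree on every other exceptional curve. It is effective by
negative definiteness, and (3) follows.
\end{proof}

Combining the last two lemmas, we obtain the convexity announced above.

\begin{lemma}\label{lem:convex}
Let $F$ and $\mu$ be as in Lemma \ref{lem:surface}. For every prime divisor $E$
over $X$ with centre $x$, every rational $0<\kappa<1$, every $\Phi$ and every
$\epsilon>0$, there is a divisorial valuation $w$ on $X$ such that
\begin{gather*}
(1-\kappa)\ord_E\phi-\epsilon\le w(\phi)\le\ord_E\phi\qquad(\phi\in\Phi),\\
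A(w)\le(1-\kappa)A(E)+\kappa\mu\ord_E(\fm)A(F)+\epsilon .
\end{gather*}
\end{lemma}

\begin{proof}
Enlarge $\Phi$ so that it is adapted to $E$ and $F$, take $V$ from Lemma
\ref{lem:surface}, and put $\lambda:=\kappa\mu\ord_E\fm$. We first work on the base
change of $\tilde V$ to $\hat\cO_{V,o}$. There is an effective exceptional divisor
$Z_0$ such that every line bundle numerically equivalent to $-Z_0$ is very ample.
This follows from Castelnuovo--Mumford regularity and the vanishing of $H^1$ for
line bundles which are the sum of the canonical class and a relatively nef class
\cite[Theorem 10.4]{K13}.

Let $M$ be a sufficiently divisible positive integer. Take a non-singular formal
curve $T_0$ with contact of order $M$ to $C_E$ at a general point, and formal
curves $T_E,T_F$ transversal to $C_E,C_F$ at other general points. The divisors
$T_0+MC_E^\vee$, $T_E+C_E^\vee$ and $T_F+C_F^\vee$ are numerically trivial. Hence
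there are $u_0,u_1\in\hat\cO_{V,o}$ with
\begin{align*}
\dv u_0&=T_0+MC_E^\vee+Z_0+\Theta_0,\\
\dv u_1&=(1-\kappa)M(T_E+C_E^\vee)+\lambda M(T_F+C_F^\vee)+Z_0+\Theta_1,
\end{align*}
where $\Theta_0$ and $\Theta_1$ cross each exceptional curve $C$ transversally at
$-Z_0\cdot C$ general points. Approximate $u_0,u_1$ to high order by functions on
$V$. This preserves their exceptional orders, the local intersection numbers of
their strict transforms with the exceptional curves, and the non-singularity of the
strict transform of $(u_0=0)$. After shrinking $V$ to an affine neighbourhood of
$o$, the curve $(u_0=0)$ is reduced and meets $(u_1=0)$ only at $o$.

Consider the pencil $(u_0+su_1=0)\subset V\times\bA^1$ and the function $t:=u_1$,
which vanishes on it exactly along $o\times\bA^1$. Make a finite base change after
which the normalised generic fibre is smooth and its points over $o$ are rational.
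Then normalise, and localise the base at a point over $s=0$. The special fibre is
still reduced, with the same branches, since the pencil is smooth at the generic
points of that fibre. We obtain a family as in Lemma \ref{lem:degenerate}.

By Lemma \ref{lem:surface}(3), $u_0$ has larger order than $u_1$ along every
exceptional curve. So the strict transform of the generic member meets the
exceptional curves at the same points, and with the same multiplicities, as that of
$(u_1=0)$. Its branches at the point of $T_E$ have types adding up to
$(1-\kappa)M\ord_E$, and those at the point of $T_F$ have types adding up to
$\lambda M\ord_F$. The special fibre has one branch $\alpha_1$ of type $M\ord_E$.
The remaining branches of both fibres correspond to $\Theta_0$ and $\Theta_1$.
Their number and their orders on $h$ are independent of $M$.

Apply Lemma \ref{lem:degenerate} with error $1$, taking
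$a_i=(3n+b)\ord_{\beta_i}h$ for the remaining branches. For $j\ne1$ the values of
$w_j$ on $\Phi$ are bounded, and $A(w_j)$ is bounded from below by
\eqref{eq:trivial}. Hence, for a constant $b'$ independent of $M$,
\begin{gather*}
(1-\kappa)M\ord_E\phi-b'\le w_1(\phi)\le M\ord_E\phi\qquad(\phi\in\Phi),\\
A(w_1)\le(1-\kappa)MA(E)+\lambda MA(F)+b' .
\end{gather*}
We take $w:=w_1/M$ with $M$ large.
\end{proof}

It remains to put the two halves together. Assume that $(S^\nu,B^\nu)$ is log
canonical over $x$ and that $(Y,\Delta)$ is not. Then there is a prime divisor $F$
with centre $x$ on $X$ and $A(F)<0$. Indeed, if a divisor of negative log
discrepancy has a larger centre through $x$, we apply Lemma \ref{lem:lift} to it
and to any divisor $G$ over it with centre $x$. Take $\mu$ for this $F$.

Set $c:=0$ if $f(S)=x$. Otherwise let $c\ge0$ be the infimum of
$A_{B^\nu}(G)/\ord_G\fm$ over the prime divisors $G$ over $S^\nu$ with centre $x$
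on $X$. By Lemma \ref{lem:near},
\begin{equation}\label{eq:lower}
A(w)\ge c\,w(\fm)
\end{equation}
for every divisorial valuation $w$ with centre $x$ which is positive on $\Psi$.
Write each $\psi\in\Psi$ as $\phi_\psi/\phi'_\psi$ with
$\phi_\psi,\phi'_\psi\in\cO_X$. Fix a rational $0<\kappa<1$ so small that
$(1-\kappa)\ord_S\phi_\psi>\ord_S\phi'_\psi$ for all $\psi$, and put
$\rho:=-\kappa\mu A(F)>0$.

There is a prime divisor $E$ with centre $x$ such that
\[
(1-\kappa)\ord_E\phi_\psi>\ord_E\phi'_\psi\quad(\psi\in\Psi),\qquad
A(E)\le(c+\rho)\ord_E\fm .
\]
If $f(S)=x$ we take $E=S$. Otherwise we choose $G$ with
$A_{B^\nu}(G)\le(c+\rho)\ord_G\fm$ and take the divisor $E_N$ of Lemma
\ref{lem:lift} with $N$ large.

Apply Lemma \ref{lem:convex} to $E$, with $\Phi$ containing all the $\phi_\psi$ and
$\phi'_\psi$. For small $\epsilon$ the valuation $w$ has centre $x$ and is positive
on $\Psi$. So \eqref{eq:lower} gives
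\[
c\bigl((1-\kappa)\ord_E\fm-\epsilon\bigr)\le A(w)
\le\bigl((1-\kappa)(c+\rho)-\rho\bigr)\ord_E\fm+\epsilon .
\]
Letting $\epsilon$ tend to zero, we find $\kappa\rho\le0$. This contradiction
finishes the proof of the theorem.

\end{document}
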